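\documentclass[10pt]{amsart}
\usepackage{latexsym, amscd, amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{theorem}

\renewcommand{\hom}{\operatorname{Hom}}
\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\ext}{\operatorname{Ext}}
\newcommand{\sext}{\mathcal{E}\!\mathit{xt}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}

\begin{document}
\title[The Eisenbud-Goto bound for normal surfaces]{The Eisenbud-Goto bound on the Castelnuovo-Mumford regularity of normal surfaces}
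\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Eisenbud-Goto inequality $\reg(X)\leq \deg(X)-\codim(X)+1$ for
every nondegenerate normal projective surface in characteristic zero. More
generally we prove it for every reduced surface which is connected in
codimension one and seminormal outside finitely many points, the singularities
at those points being arbitrary. The proof combines a bound on the regularity
of tensor products with a monotonicity property of partial elimination modules
in generic coordinates. We also obtain the inequality for projectively normal
threefolds, and up to an error of $1$ for all threefolds with isolated
singularities.
\end{abstract}
\subjclass{Primary 13D02, 13D45, 14N05}
\keywords{Castelnuovo-Mumford regularity, Eisenbud-Goto conjecture, normal
surface, generic projection, partial elimination ideal}
\maketitle

\section{introduction}
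Let $K$ be an algebraically closed field of characteristic zero, and let
$X\subset \PP^r$ be a reduced, equidimensional, nondegenerate subscheme which
is connected in codimension one. Write $I$ for its saturated ideal and set
$\reg(X)=\reg(I)$. Eisenbud and Goto \cite{EG} conjectured that
\[
\reg(X)\leq \deg(X)-\codim(X)+1.
\]
For curves this is true whatever the singularities are. The irreducible case is
due to Gruson, Lazarsfeld and Peskine \cite{GLP}, and the general case to
Giaimo \cite{Gi}, who used Caviglia's bound \cite{Ca} on the regularity of
tensor products. After work of Pinkham \cite{P}, Lazarsfeld \cite{L1} proved
the inequality for smooth surfaces. On the other hand McCullough and Peeva
\cite{MP} showed that the conjecture is false in general, and Han and Kwak
\cite{HK} found that it already fails for singular surfaces in $\PP^4.$ This
leaves the question of which singularities a surface may have. Niu \cite{N}
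proved the inequality for normal surfaces whose singularities are rational,
Gorenstein elliptic or log canonical. As far as we know it has remained open
for arbitrary normal surfaces.

In this paper we settle this case. We show in Theorem \ref{surfaces} that
\emph{the Eisenbud-Goto inequality holds for every surface which is seminormal
outside a finite set.} This includes all normal surfaces, all surfaces with
isolated singularities, Cohen-Macaulay or not, and all seminormal surfaces,
reducible or not. Thus a surface can violate the inequality only if it fails to
be seminormal along a whole curve.

There are two consequences in higher dimension. The inequality holds for every
variety which is seminormal in codimension one and whose coordinate ring $B$
satisfies $\depth B\geq \dim B-2,$ in particular for every projectively normal
threefold (Corollary \ref{depth}). Moreover a threefold with arbitrary isolated
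singularities satisfies $\reg(X)\leq\deg(X)-\codim(X)+2$ (Theorem
\ref{threefolds}). The latter bound, which exceeds the conjectured one by $1,$
was obtained by Kwak \cite{K} for smooth threefolds and by Niu and Park
\cite{NP} for threefolds with rational singularities.

Our starting point is the method of \cite{L1}, which is also that of \cite{K},
\cite{N} and \cite{NP}. One projects $X$ generically onto a hypersurface and
presents the direct image of $\OO_X$ by means of monomials in the eliminated
variables. Every generator of degree greater than $2$ makes the resulting bound
worse, and a bad singular point requires many such generators. This is the
reason for the restrictions on the singularities in earlier work.

We leave these generators out. In section 3 we use only the monomials of low
degree, which generate the direct image outside a finite set. The kernel is no
longer locally free, but Caviglia's theorem still controls the exterior powers
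of its dual. The top exterior power yields an ideal of small regularity which
annihilates the part we have missed, and this takes care of the first omitted
degree. In section 4 we show that, in generic coordinates, the later degrees
are no worse than the first one. In section 5 we apply these results to
surfaces and threefolds.

\section{Generalities}
In this section $R$ is a standard graded polynomial ring over $K,$ with
homogeneous maximal ideal $R_+.$ All modules are graded and finitely generated,
and $\widetilde M$ is the sheaf associated to $M.$ We use the partial
regularities of \cite{Ca}.

\begin{definition}
For a module $M$ and a set $\mathcal X\subseteq\mathbb N$ we put
\[
\reg^{\mathcal X}(M)=\inf\{m\in\mathbb Z\;|\; H^i_{R_+}(M)_{>m-i}=0
\text{ for all } i\in\mathcal X\}.
\]
When $\mathcal X$ is the set of positive integers we write $\reg^+(M).$
\end{definition}

If $H^0_{R_+}(M)=0,$ then $\reg^+(M)=\reg(M).$

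\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item If $0\to M'\to M\to M''\to 0$ is exact, then
$\reg^+(M)\leq\max\{\reg^+(M'),\reg^+(M'')\}.$
\item Assume $\dim M\leq 1.$ Then $\reg^+(M)\leq m$ if and only if
$M_k\to H^0(\widetilde M(k))$ is surjective for all $k\geq m.$ If $\ell$ is a
linear form vanishing at no point of the support of $\widetilde M,$ this map is
the localization map $M_k\to (M_\ell)_k.$
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is read off the long exact sequence of local cohomology. In (2) the
cokernel of the map is $H^1_{R_+}(M)_k$ and the higher local cohomology
vanishes. The last assertion holds because $\widetilde M$ is supported inside
the affine open set $\ell\neq0.$
\end{proof}

The next theorem extends a result of Sidman \cite{S}.

\begin{theorem}[Caviglia, Corollary 3.4 of \cite{Ca}]\label{tensor}
If $\dim\tor_1^R(M,N)\leq 1,$ then $\reg(M\otimes N)\leq\reg(M)+\reg(N).$
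\end{theorem}

\begin{corollary}\label{wedge}
Let $\mathcal B$ be an $m$-regular coherent sheaf on a projective space, which
is locally free outside a finite set. If a map of coherent sheaves
$\bigwedge^k\mathcal B\to\mathcal C$ is an isomorphism outside a finite set,
then $\mathcal C$ is $km$-regular.
\end{corollary}
\begin{proof}
The module $B=\bigoplus_{j\geq m}H^0(\mathcal B(j))$ is $m$-regular, and
$\dim\tor_1^R(B,N)\leq1$ for every $N.$ By Theorem \ref{tensor} and induction
$B^{\otimes k}$ is $km$-regular. Hence so is the sheaf $\mathcal B^{\otimes k},$
and so is its direct summand $\bigwedge^k\mathcal B.$ The kernel and the
cokernel of the given map have finite support, so the map is surjective on
$H^i$ of every twist for $i>0.$
\end{proof}

\section{regularity of exterior powers and projections}
In this section and the next one $X\subset\PP^r$ is a nondegenerate closed
subscheme of dimension $n\geq 2,$ degree $d$ and codimension $e,$ with
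saturated ideal $I\subset S$ and dualizing sheaf $\omega_X.$ We assume:
\begin{enumerate}
\item[(a)] $X$ is reduced, equidimensional and connected in codimension one;
\item[(b)] $X$ is Cohen-Macaulay outside a finite set;
\item[(c)] $H^i(X,\omega_X(n-i))=0$ for $0<i<n.$
\end{enumerate}
Write the coordinate ring of $\PP^r$ as
\[
S=R[t_1,\dots,t_{e-1}],\qquad R=K[x_0,\dots,x_{n+1}],
\]
where the linear space $x_0=\dots=x_{n+1}=0$ does not meet $X.$ Then $S/I$ is a
finite $R$-module, and the $x_i$ define a finite map
$\pi:X\to\PP=\PP^{n+1}.$ We write $\OO$ for $\OO_{\PP}.$

\begin{definition}
The \emph{level} of a monomial of $S$ is its degree in $t_1,\dots,t_{e-1}.$ We
denote by $S_{(j)}$ the free $R$-module spanned by the monomials of level $j,$
and we put
\[
A_j=\bigoplus_{i\leq j}S_{(i)},\qquad G_j=A_j/(I\cap A_j)\subseteq S/I,\qquad
M_j=G_j/G_{j-1}.
\]
These $R$-modules are graded by total degree. We call the $M_j$ the
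\emph{partial elimination modules} of $I.$
\end{definition}

For the rest of this section we fix $s\in\{1,2\}$ and we assume that
\begin{enumerate}
\item[(d)] the $R$-module $(S/I)/G_s$ has dimension at most $1.$
\end{enumerate}
Put $\mathcal A=\widetilde{A_s}$ and $\mathcal G=\widetilde{G_s},$ and define
$\mathcal E$ and $\mathcal Q$ by the exact sequences
\[
\begin{CD}
0 @>>> \mathcal E @>>> \mathcal A @>>> \mathcal G @>>> 0,
\end{CD}
\]
\[
\begin{CD}
0 @>>> \mathcal G @>>> \pi_*\OO_X @>>> \mathcal Q @>>> 0.
\end{CD}
\]
By (d) the sheaf $\mathcal Q$ has finite support. All the associated points of
$\mathcal G\subseteq\pi_*\OO_X$ have codimension one in $\PP,$ so $\mathcal E$
is reflexive. By (b) and (d), outside a finite set $\mathcal G$ is
Cohen-Macaulay and $\mathcal E$ is locally free.

Let $\mathcal B=\mathcal E^*,$ let $\rho$ be its rank and let
$\delta=c_1(\mathcal B).$ The sheaf $\mathcal A$ is the sum of $\OO,$ of $e-1$
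copies of $\OO(-1)$ and of $\rho-e$ copies of $\OO(-2),$ and
$c_1(\mathcal G)=d.$ Therefore $\delta=d+(e-1)+2(\rho-e),$ that is
\[
\delta-2\rho=d-e-1.
\]

\subsection{The regularity of the dual of the kernel}
The following lemma adapts the main computation of \cite{L1}.

\begin{lemma}\label{dual}
The sheaf $\mathcal B$ is $(-2)$-regular.
\end{lemma}
\begin{proof}
The support of $\mathcal Q$ has codimension at least $n+1\geq3,$ so
$\sext^i(\mathcal Q,\OO)=0$ for $i\leq2.$ By duality for the finite map $\pi$
we get
\[
\sext^1(\mathcal G,\OO)\cong\sext^1(\pi_*\OO_X,\OO)\cong\pi_*\omega_X(n+2),
\]
and so there is an exact sequence
\[
\begin{CD}
0 @>>> \mathcal A^* @>>> \mathcal B @>>> \pi_*\omega_X(n+2) @>>> 0.
\end{CD}
\]
For $0<i<n$ the space $H^i(\mathcal B(-2-i))$ embeds in $H^i(\omega_X(n-i)),$
which is zero by (c).

Since $\mathcal B^*=\mathcal E,$ Serre duality shows that
$H^{n+1}(\mathcal B(-n-3))$ is dual to $H^0(\mathcal E(1))=I_1=0.$ In the same
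way $H^{n+1}(\mathcal B(-n-2))$ is dual to $H^0(\mathcal E)=0.$ We thus have an
exact sequence
\[
0\to H^n(\mathcal B(-n-2))\to H^n(\omega_X)\to H^{n+1}(\mathcal A^*(-n-2))\to 0,
\]
whose last term has dimension $1.$ It remains to see that $H^n(\omega_X),$ or
its dual $\hom(\omega_X,\omega_X),$ also has dimension $1.$

Let $U$ be the Cohen-Macaulay locus of $X.$ Since $\omega_X$ is torsion free,
$\hom(\omega_X,\omega_X)$ embeds in $\hom(\omega_U,\omega_U)=H^0(\OO_U).$ The
complement of $U$ is finite, so a regular function on $U$ extends to the
normalization of $X$ and is constant on each irreducible component. By (a) the
scheme $U$ is reduced and connected, hence $H^0(\OO_U)=K.$
\end{proof}

\subsection{The top exterior power}
Outside a finite set $\bigwedge^\rho\mathcal B$ is isomorphic to $\OO(\delta).$
This isomorphism extends to a map
\[
\det:\textstyle\bigwedge^\rho\mathcal B\longrightarrow\OO(\delta).
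\]
Its image is $\mathcal J(\delta),$ where $\mathcal J$ is the ideal sheaf of a
finite, possibly empty, subscheme $Z\subset\PP.$

\begin{lemma}\label{ann}
We have $\mathcal J\mathcal Q=0.$
\end{lemma}
\begin{proof}
We pass to the stalks at a closed point of $\PP,$ with maximal ideal $\m,$ and
keep the same notation. The module $\mathcal Q$ has finite length, $\pi_*\OO_X$
has no submodule of finite length, and $\mathcal A$ has depth $n+1\geq3.$ Hence
\[
\mathcal Q=H^0_\m(\mathcal Q)\subseteq H^1_\m(\mathcal G)\cong H^2_\m(\mathcal E).
\]
The ideal $\mathcal J$ is generated by elements $a=\det(b_1\wedge\dots\wedge b_\rho)$
with $b_i\in\mathcal B.$ Define $v_i\in\hom(\mathcal B,\OO)=\mathcal E$ by
\[
v_i(b)=\det(b_1\wedge\dots\wedge b_{i-1}\wedge b\wedge b_{i+1}\wedge\dots\wedge b_\rho).
\]
Cramer's rule gives $av=\sum_i b_i(v)v_i$ for all $v\in\mathcal E$; it is enough
to check this over the fraction field. So multiplication by $a$ on $\mathcal E$
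factors through $\OO^\rho.$ Since $H^2_\m(\OO^\rho)=0,$ the element $a$
annihilates $H^2_\m(\mathcal E),$ and therefore $\mathcal Q.$
\end{proof}

\begin{proposition}\label{low}
Under the assumptions {\rm(a)--(d)} we have:
\begin{enumerate}
\item $\reg^+(G_s)\leq d-e$;
\item $\reg^+(M_{s+1})\leq d-e+s-1.$
\end{enumerate}
\end{proposition}
\begin{proof}
The map $\det$ induces a map
$\bigwedge^{\rho-1}\mathcal B\to\mathcal B^*(\delta)=\mathcal E(\delta).$ Both
this map and $\bigwedge^\rho\mathcal B\to\mathcal J(\delta)$ are isomorphisms
outside a finite set. By Lemma \ref{dual} and Corollary \ref{wedge},
\[
\reg(\mathcal E)\leq\delta-2(\rho-1)=d-e+1,\qquad
\reg(\mathcal J)\leq\delta-2\rho=d-e-1.
\]

We prove (1). For $1\leq i\leq n+1$ we have $H^i_{R_+}(A_s)=0,$ so
$H^i_{R_+}(G_s)_k$ embeds in
\[
H^{i+1}_{R_+}(I\cap A_s)_k=H^i(\mathcal E(k)).
\]
This is zero for $k>d-e-i.$ For $i>n+1$ the local cohomology of $G_s$ vanishes
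because $\dim G_s\leq n+1.$

We now prove (2). The sheaf $\widetilde M_{s+1}$ is contained in $\mathcal Q,$
so by Lemma \ref{ann} it is a quotient of $\widetilde S_{(s+1)}\otimes\OO_Z,$
which is a sum of copies of $\OO_Z(-s-1).$ Let $k\geq d-e+s-1.$ Then
$H^1(\mathcal J(k-s-1))=0,$ so $R_{k-s-1}$ maps onto $H^0(\OO_Z(k-s-1)).$ A
surjection of sheaves with finite support is surjective on sections. Hence
$(S_{(s+1)})_k$ maps onto $H^0(\widetilde M_{s+1}(k)),$ and Lemma
\ref{basic}(2) applies.
\end{proof}

\section{The Castelnuovo-Mumford regularity in terms of partial elimination modules}
For $F\in S$ let $F_{(j)}$ be its component of level $j,$ and put
\[
L_j=\{F_{(j)}\;|\;F\in I\cap A_j\}\subseteq S_{(j)}.
\]
Then $M_j=S_{(j)}/L_j$ and $t_aL_j\subseteq L_{j+1}$ for every $a.$ When there
is only one variable $t_a,$ the $L_j$ are the partial elimination ideals of
Green \cite{Gr}. The next lemma is an infinitesimal analogue of Galligo's
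theorem \cite{Ga} that generic initial ideals are Borel-fixed.

\begin{lemma}\label{stable}
After a general linear change of coordinates we have
\begin{equation}\label{eqstable}
t_a\frac{\partial}{\partial x_i}(L_j)\subseteq L_{j+1}
\qquad\text{for all } a,\ i \text{ and } j.
\end{equation}
\end{lemma}
\begin{proof}
Choose a monomial order which compares monomials of the same degree first by
their level. There is a nonempty open set $\Omega\subseteq GL_{r+1}(K)$ on which
the initial ideal of $gI$ is constant (\cite{E}, Theorem 15.18). A form lies in
$A_j$ exactly when its leading monomial does. So for all $j$ and $k$ the
dimension of $(gI\cap A_j)_k$ is the same for every $g\in\Omega.$ Fix
$g\in\Omega$ and replace $I$ by $gI.$

Let $\gamma_\varepsilon$ be the substitution $x_i\mapsto x_i+\varepsilon t_a,$
which fixes the other variables, and consider the linear maps
\[
I_k\longrightarrow (S/A_j)_k,\qquad F\longmapsto\gamma_\varepsilon F.
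\]
They depend polynomially on $\varepsilon.$ We have $\gamma_\varepsilon g\in\Omega$
for $\varepsilon=0,$ and hence for all but finitely many $\varepsilon.$ So the
rank at $\varepsilon=0$ is the generic rank, and every element of the kernel at
$\varepsilon=0$ lifts to the kernel over $K[\varepsilon]_{(\varepsilon)}.$

Thus for each $F\in(I\cap A_j)_k$ there is $F'\in I_k$ such that
$\gamma_\varepsilon(F+\varepsilon F')$ has level at most $j$ modulo
$\varepsilon^2.$ The coefficient of $\varepsilon$ gives
\[
F'+t_a\frac{\partial F}{\partial x_i}\in A_j.
\]
It follows that $F'\in I\cap A_{j+1}$ and that
$F'_{(j+1)}=-t_a\,\partial F_{(j)}/\partial x_i.$
\end{proof}

The module $M_{j+1}$ is a quotient of a sum of copies of $M_j(-1),$ so one
expects to lose $1$ in regularity at each level. The derivations in
(\ref{eqstable}) preserve the total degree, and they remove this loss.

\begin{proposition}\label{monotone}
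Assume {\rm(\ref{eqstable})}. If $\dim M_j\leq1,$ then $\dim M_{j+1}\leq1$ and
\[
\reg^+(M_{j+1})\leq\reg^+(M_j).
\]
\end{proposition}
\begin{proof}
Since $M_{j+1}=\sum_at_aM_j,$ the support of $M_{j+1}$ lies in that of $M_j.$
Choose $\ell\in R_1$ vanishing at no point of the support of $\widetilde M_j.$
By Lemma \ref{basic}(2) it is enough to prove the following: if
$(M_j)_k\to((M_j)_\ell)_k$ is surjective, so is
$(M_{j+1})_k\to((M_{j+1})_\ell)_k.$

If $k<j,$ then $(M_j)_k=0.$ So $(M_j)_\ell$ vanishes in degree $k,$ hence in
all degrees, and $(M_{j+1})_\ell=0$ as well.

Assume $k\geq j.$ By the quotient rule, (\ref{eqstable}) and the inclusion
$t_aL_j\subseteq L_{j+1},$ each derivation $t_a\,\partial/\partial x_i$ maps
$(L_j)_\ell$ into $(L_{j+1})_\ell.$ The space $((M_{j+1})_\ell)_k$ is spanned by
the classes of the elements $t_au,$ where $u\in(S_{(j)})_\ell$ has degree
$k-1.$ Such a $u$ is homogeneous of degree $k-1-j$ in the $n+2$ variables
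$x_i,$ so Euler's formula gives
\[
(n+1+k-j)\,t_au=\sum_{i=0}^{n+1}t_a\frac{\partial (x_iu)}{\partial x_i}.
\]
Each $x_iu$ has degree $k,$ so by hypothesis it is congruent modulo
$(L_j)_\ell$ to a polynomial $p_i\in(S_{(j)})_k.$ Therefore
\[
t_au\equiv\frac1{n+1+k-j}\sum_{i=0}^{n+1}t_a\frac{\partial p_i}{\partial x_i}
\pmod{(L_{j+1})_\ell},
\]
and the right hand side is a polynomial.
\end{proof}

We say that a finite subscheme $\Phi$ of a projective space is \emph{separated
in degree $s$} if the forms of degree $s$ map onto $H^0(\OO_\Phi(s)).$

\begin{theorem}\label{general}
Let $X$ satisfy {\rm(a)}, {\rm(b)} and {\rm(c)}, let $Y$ be a general
hyperplane section of $X,$ and let $s\in\{1,2\}.$ Assume that all the fibers of
a general projection $Y\to\PP^n$ are separated in degree $s.$ Then
\[
\reg(X)\leq d-e+s.
\]
\end{theorem}
\begin{proof}
Choose general coordinates. Then (\ref{eqstable}) holds, and the restriction of
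$\pi$ over the hyperplane $x_{n+1}=0$ of $\PP$ is a general projection of a
general hyperplane section.

Let $y$ be a point of this hyperplane, with $x_i(y)\neq0,$ and let
$\Phi=\pi^{-1}(y).$ The functions $x_h/x_i$ are constant on $\Phi.$ So the
image of $\widetilde{A_s}\otimes K(y)$ in $H^0(\OO_\Phi)$ is the image of
$S_s/x_i^s,$ which is everything by hypothesis. By Nakayama's lemma the support
of $\pi_*\OO_X/\widetilde{G_s}$ misses a hyperplane of $\PP.$ Hence it is
finite, and (d) holds.

Propositions \ref{low} and \ref{monotone} now give
\[
\reg^+(G_s)\leq d-e,\qquad \reg^+(M_j)\leq d-e+s-1\quad\text{for all } j>s.
\]
We have $G_j=S/I$ for $j\gg0,$ so $\reg^+(S/I)\leq d-e+s-1$ by Lemma
\ref{basic}(1). The local cohomology of $S/I$ is the same over $R$ and over
$S,$ and it vanishes in cohomological degree $0$ because $I$ is saturated.
Therefore $\reg(I)=\reg(S/I)+1\leq d-e+s.$
\end{proof}

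The hypothesis on the fibers involves only a general hyperplane section, so it
places no restriction on the singularities of $X$ at finitely many points.

\section{regularity of surfaces and threefolds}
We use two facts about seminormality. First, a reduced one-dimensional local
ring $(A,\m)$ with finite normalization $\overline A$ is seminormal if and only
if $\m$ is the Jacobson radical $\rad\overline A$ (see \cite{T}). Second, in
characteristic zero a general hyperplane section of a seminormal
quasi-projective scheme is seminormal \cite{CGM}.

\subsection{Bounds on the regularity of surfaces}
The following is a form of a vanishing theorem of Arapura and Jaffe \cite{AJ}.
We deduce it from Mumford's theorem \cite{Mu} that $H^1(\mathcal L^{-1})=0$ for
an ample line bundle $\mathcal L$ on a normal projective surface in
characteristic zero.

\begin{lemma}\label{vanishing}
Let $X\subset\PP^r$ be a reduced scheme of pure dimension $2$ which is
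seminormal outside a finite set. Then $H^1(X,\omega_X(1))=0.$
\end{lemma}
\begin{proof}
Let $\overline X$ be the normalization of $X,$ and let $D$ be the union of the
curves along which $X$ is not normal. Let $\Gamma$ be the normalization of $D,$
and $\overline\Gamma$ the normalization of the union of the curves of
$\overline X$ lying over $D.$ We regard all sheaves as sheaves on $X,$ by taking
direct images.

The map $\overline\Gamma\to\Gamma$ is a finite surjective map of smooth curves.
By means of the trace, $\OO_{\overline\Gamma}/\OO_\Gamma$ is a direct summand of
$\OO_{\overline\Gamma}.$ Let $\mathcal F$ and $\mathcal C$ be the kernel and the
image of the restriction map
$\OO_{\overline X}\to\OO_{\overline\Gamma}/\OO_\Gamma,$ so that
\[
\begin{CD}
0 @>>> \mathcal F @>>> \OO_{\overline X} @>>> \mathcal C @>>> 0
\end{CD}
\]
is exact. As $\mathcal C$ embeds in $\OO_{\overline\Gamma},$ it has no sections
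with finite support and $H^0(\mathcal C(-1))=0.$ The first property shows that
$\mathcal F$ has depth $2$ at every closed point. The second one and Mumford's
theorem give $H^1(\mathcal F(-1))=0.$

Clearly $\OO_X\subseteq\mathcal F.$ If $A$ is the local ring of $X$ at a generic
point of $D,$ the stalk of $\mathcal F$ there is $A+\rad\overline A=A.$ Hence
$\mathcal F/\OO_X$ has finite support, and
\[
\omega_X=\sext^{r-2}(\OO_X,\omega_{\PP^r})\cong\sext^{r-2}(\mathcal F,\omega_{\PP^r}).
\]
Since $\mathcal F$ is Cohen-Macaulay,
$H^1(\omega_X(1))\cong\ext^{r-1}(\mathcal F(-1),\omega_{\PP^r}).$ This space is
dual to $H^1(\mathcal F(-1))=0.$
\end{proof}

The next lemma is classical for smooth irreducible curves (\cite{H}, IV.3).

\begin{lemma}\label{fibers}
Let $C\subset\PP^N,$ $N\geq2,$ be a reduced seminormal curve. Then all the
fibers of a general projection $C\to\PP^2$ are separated in degree $1.$
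\end{lemma}
\begin{proof}
The projection is given by three general linear forms. Its center $\Lambda$
misses any prescribed subvariety of dimension at most $2.$

Let $c$ be a singular point of $C,$ with local ring $(A,\m).$ Since $\Lambda$
misses the cone over $C$ with vertex $c,$ the fiber $\Phi$ through $c$ is
supported at $c.$ It is cut out by a general pencil of linear forms through
$c.$ The linear forms through $c$ generate $\m=\rad\overline A,$ so a general
member $l$ of the pencil satisfies $l\overline A=\m.$ Then $\m^2=l\m,$ and
$\OO_\Phi$ is a quotient of $A/\m^2.$ Hence $\Phi$ is separated in degree $1.$

All the other fibers lie in the smooth locus $C^\circ.$ A scheme of length at
most $2$ is separated in degree $1,$ so it suffices to show that no subscheme
$\zeta\subset C^\circ$ of length $3$ lies in a fiber. These subschemes form a
family of dimension $3.$ If $\zeta$ spans a plane, then three general linear
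forms restrict to a general $3\times3$ matrix on $\zeta,$ and $\zeta$ lies in a
fiber only when this matrix has rank at most $1.$ That is a condition of
codimension $4,$ so it is not satisfied by any such $\zeta.$

If $\zeta$ spans a line and lies in a fiber, then the line meets $\Lambda.$ We
are left with showing that these trisecant lines sweep out a set of dimension
at most $2.$ They form a family of dimension at most $2,$ and only a component
of dimension $2$ needs attention. The general member of such a component joins
general points $c_1,c_2$ of two, possibly equal, components of $C.$ It is not
tangent to $C^\circ,$ since the tangent lines form a family of dimension at
most $1,$ and so it meets $C^\circ$ in a third point $c_3.$

Projection from $c_1$ maps the branches of $C$ at $c_2$ and $c_3$ into the same
curve, at a general point of that curve. Hence the tangent line at $c_2$ lies
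in the plane spanned by the secant and by the tangent line at $c_3.$ By
symmetry so does the tangent line at $c_1.$ By Terracini's lemma the join of
the two components has dimension at most $2.$
\end{proof}

We can now prove the main result.

\begin{theorem}\label{surfaces}
Let $X\subset\PP^r$ be a nondegenerate reduced scheme of pure dimension $2,$
connected in codimension one, over an algebraically closed field of
characteristic zero. If $X$ is seminormal outside a finite set, then
\[
\reg(X)\leq\deg(X)-\codim(X)+1.
\]
In particular this holds if $X$ is a normal surface, or an irreducible surface
with isolated singularities.
\end{theorem}
\begin{proof}
Condition (a) is assumed. A reduced surface is Cohen-Macaulay outside a finite
set, which is (b). Condition (c) is Lemma \ref{vanishing}. A general hyperplane
avoids the finitely many points where $X$ is not seminormal, so it cuts out a
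reduced seminormal curve. By Lemma \ref{fibers} we may apply Theorem
\ref{general} with $s=1.$
\end{proof}

\begin{remark}
Equality holds for the cone over a smooth rational curve of degree $d$ in
$\PP^{e+1}$ having a $(d-e+1)$-secant line; such curves are discussed in
\cite{GLP}. The hypothesis of seminormality cannot be dropped, because of the
surfaces constructed in \cite{HK}.
\end{remark}

\subsection{Consequences in higher dimension}

\begin{corollary}\label{depth}
Let $X\subset\PP^r$ be a nondegenerate variety of dimension $n\geq2,$ with prime
ideal $I\subset S.$ Assume that $X$ is seminormal in codimension one and that
$\depth S/I\geq\dim S/I-2.$ Then
\[
\reg(X)\leq\deg(X)-\codim(X)+1.
\]
In particular this holds for every projectively normal threefold.
\end{corollary}
\begin{proof}
We have $\depth S/I\geq n-1.$ So $n-2$ general linear forms are a regular
sequence on $S/I,$ and the quotient by them has positive depth. This quotient
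is therefore the homogeneous coordinate ring of a general surface section $X'.$
In particular $X'$ is nondegenerate, and it has the same regularity, degree and
codimension as $X.$ By Bertini's theorem and \cite{CGM} the surface $X'$ is
integral and seminormal outside a finite set, so Theorem \ref{surfaces}
applies. For the last assertion, a normal graded domain of dimension $4$ has
depth at least $2.$
\end{proof}

\begin{theorem}\label{threefolds}
Let $X\subset\PP^r$ be a nondegenerate irreducible threefold with isolated
singularities. Then
\[
\reg(X)\leq\deg(X)-\codim(X)+2.
\]
If moreover the trisecant lines of a general hyperplane section $Y$ sweep out a
set of dimension at most $3,$ then $\reg(X)\leq\deg(X)-\codim(X)+1.$
\end{theorem}
\begin{proof}
Conditions (a) and (b) are clear. Let $\mu:X'\to X$ be a resolution of
singularities. The natural map $\mu_*\omega_{X'}\to\omega_X$ is an isomorphism
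outside a finite set. By the vanishing theorems of Grauert-Riemenschneider and
Kawamata-Viehweg (\cite{L2}, Section 4.3) we have $H^i(\mu_*\omega_{X'}(k))=0$
for $i,k>0.$ This gives (c).

The surface $Y$ is smooth, so the fibers of a general projection $Y\to\PP^3$
have length at most $3$ (\cite{Ma}; see also \cite{L1}). A scheme of length at
most $3$ is separated in degree $2,$ and Theorem \ref{general} with $s=2$ gives
the first bound. Such a scheme is also separated in degree $1,$ unless it has
length $3$ and lies on a line. A collinear fiber of length $3$ spans a
trisecant line meeting the center of the projection. Under the additional
hypothesis a general center, which has codimension $4,$ meets no trisecant
line. We can then take $s=1.$
\end{proof}

\begin{remark}
We have not proved the bound $\deg(X)-\codim(X)+1$ for all threefolds with
isolated singularities: when (d) fails for $s=1,$ the module $M_2$ has
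dimension at least $2$ and Proposition \ref{monotone} does not apply to it. The
assumption on the characteristic is used in Corollary \ref{wedge}, in
Proposition \ref{monotone} and throughout this section, and we make no claim in
positive characteristic.
\end{remark}

\end{document}
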